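\documentclass[12pt, reqno, a4paper]{amsart}
\usepackage{amsmath, amsthm, amssymb}
\usepackage[margin=2.8cm]{geometry}
\usepackage{hyperref}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\cD}{\check{D}}
\newcommand{\mc}{\mathcal}
\newcommand{\mf}{\mathfrak}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\rk}{rk}

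\begin{document}
\title[Ax-Schanuel with polynomial degree bounds]{Ax-Schanuel with polynomial degree bounds for variations of mixed Hodge structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By the Ax-Schanuel theorem for variations of mixed Hodge structures, an atypical intersection of an algebraic variety $V$ with the graph of the period mapping lies over a proper weakly special subvariety. We prove that this subvariety can be chosen of degree polynomial in $\deg V$. The result holds for every admissible graded-polarized integral variation, and the exponent depends only on the rank and on the dimension of the base. The main step is a polynomial bound for the discriminant of the fixed part of the variation over a subvariety of given degree.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation}
Ax's theorem on the exponential function \cite{Ax} has been carried over to Shimura varieties by Mok-Pila-Tsimerman \cite{MPT} and to pure variations of Hodge structures by Bakker-Tsimerman \cite{BT}. The mixed case is due to Chiu \cite{C} and, independently, Gao-Klingler \cite{GK}. Later versions allow derivatives \cite{C2}, period torsors \cite{BT2} and principal connections \cite{BCFN}. These theorems say that if an algebraic variety $V$ meets the graph of the period mapping in a component of excessive dimension, then this component lies over a proper weakly special subvariety $Y$. They do not say how large $Y$ is in terms of $V$.

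For tori, explicit bounds go back to Bombieri-Masser-Zannier \cite{BMZ}. In general, finitely many families of subvarieties $Y$ suffice when $V$ varies in an algebraic family; see Daw-Ren \cite{DR} and Baldi-Urbanik \cite{BU}, the latter of whom also give an algorithm. Urbanik \cite{U1} studied the weakly special subvarieties of bounded degree. Explicit degree bounds are known for exceptional loci \emph{inside} a given variety, by Daw-Javanpeykar-K\"uhne \cite{DJK}, Pila-Scanlon \cite{PilSca} and Binyamini-Daw \cite{BD}. For instance, \cite{BD} shows that the weakly optimal subvarieties of a subvariety $Z$ of a pure Shimura variety have degree polynomial in $\deg Z$. This does not bound their weakly special closures, which need not be contained in $Z$.

In this paper we prove a polynomial bound for the degree of $Y$ itself. No assumption is made on the compactness of the base, on the Hodge numbers, or on fields of definition.

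\subsection{Statement of results}\label{statements}
Let $X$ be a smooth irreducible quasiprojective complex variety of dimension $n$. Let $\mc{H}=(\mc{H}_{\ZZ},\mc{W}_\bullet,\mc{F}^\bullet,\mc{Q})$ be an admissible graded-polarized variation of mixed $\ZZ$-Hodge structures of rank $\ell$ on $X$. Lattices are torsion free and polarizations take integer values. Write $H$ for the fiber at a base point and $\Gamma\subset\GL(H_{\ZZ})$ for the monodromy group. We fix a basis of $H_{\ZZ}$.

Let $Z\subset X$ be an irreducible subvariety. Denote by $\bP_Z$ the identity component of the Zariski closure of the monodromy group of the smooth locus $Z^{sm}$, and by $\Lambda_Z\subset H_{\ZZ}$ the lattice of $\bP_Z$-invariant vectors. The Hodge filtrations along $Z^{sm}$, transported to $H$, lie in a single $\bP_Z(\CC)$-orbit $\cD_Z$ \cite[Appendix A]{C}. These three objects are well defined up to the action of $\Gamma$. Put $\cD:=\cD_X$. Let $W\subset X\times\cD$ be the graph of the multivalued period mapping, and let $p_X$ be the projection to $X$.

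\begin{definition}
An irreducible subvariety $Y\subset X$ is \textbf{weakly special} if $\dim\bP_{Y'}>\dim\bP_Y$ for every irreducible $Y'\supsetneq Y$. A \textbf{weakly special closure} of $Z$ is a weakly special $Y\supset Z$ with $\dim\bP_Y=\dim\bP_Z$.
\end{definition}

These are the weakly special subvarieties defined by weak Mumford-Tate domains; see \cite[Appendix A]{C} and \cite[\S 4.4]{BU}. A weakly special closure exists for dimension reasons.

Fix locally closed projective embeddings of $X$ and $X\times \cD$. The degree of an algebraic set is the sum of the degrees of the closures of its irreducible components. \emph{In the statements below, $\kappa$ depends only on $n$ and $\ell$, while $C$ depends only on the data fixed so far.}

\begin{thm}\label{main}
Let $V\subset X\times\cD$ be an irreducible algebraic subvariety, and let $U\subset V$ be an irreducible analytic subset of an open subset of $W$. Then $p_X(U)$ is contained in a weakly special subvariety $Y$ with
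$$\dim\cD_Y\leq\dim V-\dim U\qquad\text{and}\qquad \deg Y\leq C(\deg V)^{\kappa}.$$
In particular, if $\dim V-\dim U<\dim\cD$, then $p_X(U)$ lies in a proper weakly special subvariety of degree at most $C(\deg V)^{\kappa}$.
\end{thm}

Taking for $V$ the Zariski closure of $U$ and forgetting the degree, one recovers the main theorems of \cite{C} and \cite{GK}. (In \cite{C}, $W$ is a union of translates of our $W$, and $U$ lies in one of them.) Theorem \ref{main} will be deduced from the following result.

\begin{thm}\label{closure}
Every weakly special closure of an irreducible subvariety $Z\subset X$ of degree at most $d$ has degree at most $Cd^{\kappa}$. As $Z$ varies, the groups $\bP_Z$ fall into at most $Cd^\kappa$ classes under conjugation by $\Gamma$.
\end{thm}

Call an irreducible $A\subset Z$ \emph{weakly optimal} in $Z$ if $\dim\cD_{A'}-\dim A'>\dim\cD_A-\dim A$ for every irreducible $A'$ with $A\subsetneq A'\subset Z$. For Shimura varieties this is the notion used in \cite{DR} and \cite{BD}. We obtain a polynomial form of the geometric Zilber-Pink theorem.

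\begin{cor}\label{optimal}
If $Z$ has degree at most $d$, then the weakly optimal subvarieties $A$ of $Z$ and their weakly special closures have degree at most $Cd^\kappa$. The groups $\bP_A$ fall into at most $Cd^\kappa$ classes under conjugation by $\Gamma$.
\end{cor}

The link between $Z$ and its weakly special closure is a discriminant. For a graded-polarized mixed $\ZZ$-Hodge structure $\Lambda$, with polarization $Q_j$ on the lattice $\Gr_j\Lambda$, put
$$\Delta(\Lambda):=\prod_j|\det Q_j|.$$
An \emph{embedding} $\Lambda\to\mc{H}_x$ is a morphism of mixed $\ZZ$-Hodge structures whose associated graded preserves the polarizations. Let $X(\Lambda)$ be the set of $x\in X$ for which an embedding exists. By the theorem of the fixed part \cite{SZ}\cite{A}, $\Lambda_Z$ is a graded-polarized mixed Hodge structure and $Z^{sm}\subset X(\Lambda_Z)$.

\begin{thm}\label{fixed}
For every irreducible $Z\subset X$, some $\Gamma$-translate of $\Lambda_Z$ has a basis whose coordinates are at most $C(\deg Z)^\kappa$ in absolute value. Moreover, $\Delta(\Lambda_Z)\leq C(\deg Z)^\kappa$.
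\end{thm}

\begin{thm}\label{locus}
For every graded-polarized mixed $\ZZ$-Hodge structure $\Lambda$, the set $X(\Lambda)$ is Zariski closed and has degree at most $C\Delta(\Lambda)^\kappa$.
\end{thm}

Theorem \ref{locus} is a quantitative form of the algebraicity of Hodge loci \cite{CDK}\cite{BBKT}. Related degree estimates in the pure case are due to Urbanik \cite{U2}.

\begin{remark}
We do not determine the best exponent, and we do not claim that $C$ is effective. Section \ref{lower} shows that $\kappa\geq n-1$ is necessary in Theorems \ref{main} and \ref{closure}. It also shows that the exponent in Theorem \ref{closure} cannot be bounded in terms of the dimension of the weakly special closure alone.
\end{remark}

\subsection{Ideas of proof}
Most of the work goes into Theorem \ref{fixed}, where we may assume that $Z$ is a curve of degree $d$. We show that a flat section which is not single valued has, somewhere on the curve, two distinct branches of polynomially bounded norm. Each application of this fact cuts a lattice containing $\Lambda_Z$ down by equations of polynomial size. The proof, in Section \ref{sec:fixed}, is a quantitative version of the curvature argument of Griffiths and Schmid for the theorem of the fixed part \cite[\S 7]{Sch}.

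That argument needs the topology of the curve to be carried by points at distance at least $\exp(-d^{O(1)})$ from the boundary of $X$. The degree alone does not guarantee this. Deforming the curve to one of small height in its Chow variety is not enough either: the dimension of the Chow variety grows with $d$, and the available height bounds are exponential. We proceed in two steps.
\begin{enumerate}
\item In Section \ref{sec:small} we replace the curve by another one with the same fixed part, which belongs to a family with boundedly many parameters and equations of polynomial size. The tool is an auxiliary polynomial, of the kind familiar from transcendence theory and from the study of Seshadri constants \cite{EKL}. For polynomial height estimates in foliations, compare \cite{Bin}.
\item In Section \ref{sec:model} we move to a member of small height of this family. Since $X$ need not be defined over $\ol{\QQ}$, this also moves $X$, by a distance $e^{-d}$. Back in $X$ the curve is only approximately holomorphic, but the error is smaller than every power of $1/d$.
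\end{enumerate}

Theorem \ref{locus} is proved in Section \ref{sec:locus}, using o-minimality and a variant of Orr's height bound for Siegel sets \cite{Orr}. In Section \ref{sec:main} we deduce the remaining results by keeping track of degrees in the differential argument of Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}. Three standard facts on monodromy groups are proved in Appendix \ref{app}.

\section{Reductions and conventions}\label{sec:conv}

We write $O_*(1)$ for a quantity bounded in terms of $n$ and $\ell$ only. The constants implied by $\ll$ and $O(\cdot)$ may depend on all the fixed data. We write $\poly(d)$ for a quantity that is $\ll d^{O_*(1)}$. Since $d$ is always an upper bound for a degree, we may assume that it is large.

Apply B\'ezout's inequality to the graph of a fixed morphism of quasiprojective varieties. It shows that taking preimages, or closures of images, multiplies degrees by at most a constant. Our statements are therefore independent of the embeddings, and we may replace $X$ by a finite \'etale cover.

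From now on $\Gamma$ is neat. Then every subgroup of $\Gamma$ has connected Zariski closure, and the local monodromy at infinity is unipotent. If a connected manifold $\Sigma$ maps to $X$, we write $\Lambda(\Sigma)\subset H_{\ZZ}$ for the lattice of $\pi_1(\Sigma)$-invariants, which is well defined up to $\Gamma$. For an irreducible variety we use its smooth locus, so that $\Lambda(Z)=\Lambda_Z$.

Let $\ol{X}$ be a smooth projective compactification with simple normal crossing boundary $\partial X$. Let $(E,\nabla)$ be the algebraic flat bundle of $\mc{H}$ and let $\ol{E}$ be its canonical extension. Fix smooth hermitian metrics on $\ol{E}$ and on $T_{\ol{X}}(-\log\partial X)$. \emph{Tangent vectors and forms on $X$ are always measured in this logarithmic metric.} Using a Riemannian distance on $\ol{X}$, put
$$y(x):=1+\max\{0,-\log\dist(x,\partial X)\}.$$

Cover $\ol{X}$ by finitely many coordinate polydiscs, each relatively compact in a larger one. Then cover $X$ by finitely many open products $\Phi_i$ of sectors and discs in these polydiscs. Parallel transport along fixed paths identifies $\mc{H}_{\ZZ}|_{\Phi_i}$ with $H_{\ZZ}$.

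A basis $e_1,\dots,e_m$ of a Euclidean space is \emph{$c$-reduced} if its Gram-Schmidt decomposition $e_j=e_j^*+\sum_{i<j}\mu_{ij}e_i^*$ satisfies $|\mu_{ij}|\leq c$ and $|e_i^*|\leq c|e_{i+1}^*|$. We will use the following known results, valid on each $\Phi_i$.

\begin{itemize}
\item[(H1)] The metric of $\ol{E}$ and a constant metric on $H_{\CC}$ differ by a factor $\ll y^{O_*(1)}$. The same holds for the Hodge metric and the induced metric on each $\Gr_j\ol{E}$. The Higgs field of $\Gr_j\mc{H}$ is bounded in the Hodge metric. See \cite{Sch} and \cite[Theorem 5.21]{CKS}.
\item[(H2)] The filtration $\mc{F}_x^\bullet$ of $H_{\CC}$ is an $\RR_{an,\exp}$-definable function of $x$ \cite[Prop.~5.2]{BBKT}.
\item[(H3)] There are a constant $c$ and finitely many bases of $\Gr_jH_{\QQ}$ such that, for each $x$, one of them is $c$-reduced for the Hodge metric at $x$ \cite[Theorem 1.5 and its proof]{BKT}.
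\item[(H4)] The $\mf{sl}_2$-splitting $s_x:\Gr H_{\RR}\to H_{\RR}$ of the weight filtration is a bounded function of $x$. This splitting is functorial for morphisms of real mixed Hodge structures \cite[Theorem 2.18, Cor.~2.34]{BP}.
\end{itemize}

\section{Horizontal curves in small families}\label{sec:small}

\subsection{Spreading out}\label{spread}
Cover $X$ by finitely many affine charts which are standard \'etale over $\Aff^n$ and on which $E$ is trivial. Each chart is a closed subvariety of $\Aff^{n+2}$. Cover $\ol{X}$ by finitely many Zariski open sets $O_\nu$ with regular functions $f_{\nu1},\dots,f_{\nu n}$, such that $\partial X\cap O_\nu$ is the zero set of $\prod_if_{\nu i}$ and the forms $df_{\nu i}/f_{\nu i}$ are a basis of $\Omega^1(\log\partial X)$ on $O_\nu$.

These data and $(E,\nabla)$ are defined over a finitely generated field. Let $\tau^0\in\CC^k$ be a transcendence basis of this field. The data are then the fiber, at a point $t_0$ above $\tau^0$, of a family of data of the same kind over a $\QQ$-variety $T\subset\Aff^{k+2}$ which is finite \'etale over an open subset of $\Aff^k$. In particular we have a smooth projective family $(\ol{X}_t)_{t\in T}$ with relative normal crossing boundary. The lattice and the Hodge structure are not spread out. The number $k$ need not be $O_*(1)$, and it will only affect constants.

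Fix $1\leq r\leq\ell$. Over one of the charts, the total space of $E^{\oplus r}$ spreads out to a $\QQ$-variety
$$\EE\subset\Aff^k\times\Aff^m,\qquad m=n+4+r\ell,$$
with coordinates $(\tau,x)$. The connection gives commuting vector fields $\partial_1,\dots,\partial_n$ on $\EE$ which kill $\tau$ and are dual to the \'etale coordinates $x_1,\dots,x_n$. We extend them to polynomial vector fields on the ambient space.

An irreducible subvariety of a fiber $\EE_\tau\subset\Aff^m$ is \emph{horizontal} if its tangent spaces at smooth points lie in the span of the $\partial_i$. It lies over a single point of $T$, and the $r$ tautological sections are flat along its smooth locus.

\subsection{Small polynomials}
The \emph{size} of an integer polynomial is the maximum of its degree and of the logarithm of the sum of the absolute values of its coefficients. A polynomial is \emph{small} if it has integer coefficients, involves $\tau$ and $O_*(1)$ further variables, and has size $\poly(d)$.

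Sums, products and determinants formed from $\poly(d)$ small polynomials are small. So is the result of applying to a small polynomial $\poly(d)$ derivations with small coefficients. By Gelfond's inequality, factors of small polynomials are small. These constructions will be nested only $O_*(1)$ times.

\begin{lemma}\label{elim}
Let $A$ be an irreducible component over $\ol{\QQ}$ of the zero set of a family of small polynomials. Let $v$ be a list of coordinates which includes $\tau$ and is a transcendence basis of $\ol{\QQ}(A)$. Let $f$ be a quotient of small polynomials whose denominator is nonzero on $A$. Then the irreducible polynomial $R\in\ZZ[v,\zeta]$ with $R(v,f)=0$ on $A$ is small.
\end{lemma}

\begin{proof}
The closure of the graph of $f$ is again a component of the zero set of small polynomials, and its codimension $c$ is $O_*(1)$. It is therefore a component of the zero set of $c$ small polynomials. Indeed, choose these successively as integer linear combinations of the given ones. At each step the combination must be nonzero on $\poly(d)$ given components, so $\poly(d)$ coefficients of absolute value $\poly(d)$ suffice.

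By the arithmetic B\'ezout inequality, the zero set of $c$ polynomials of size at most $s$ has degree and logarithmic height $O(s^{c+1})$. A coordinate projection increases the height by at most a constant times the degree. For both facts see \cite[\S 2.2]{KPS}; the constants depend only on the number of variables. Hence the hypersurface $R=0$ has degree and height $\poly(d)$, and $R$ is small.
\end{proof}

\subsection{Interpolation}
Let $K\subset\EE_{\tau^0}$ be a horizontal curve of degree $O(d)$. An \emph{adapted system} consists of small polynomials $P_1,\dots,P_c\in\ZZ[\tau,s,x]$ and a complex value $a$ of the tuple $s$, subject to two conditions after the substitution $(\tau,s)=(\tau^0,a)$:
\begin{itemize}
\item the $P_i$ vanish on $K$;
\item some $c\times c$ minor $J$ of $(\partial P_i/\partial x_j)$ is not identically zero on $K$.
\end{itemize}
A unique component $A\subset\Aff^m$ of the zero set then contains $K$. It has dimension $e=m-c$ and degree $\poly(d)$. The set $A^\circ:=A\cap\{J\neq0\}$ is smooth, and the $e$ coordinates not used in forming $J$ are \'etale on it.

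Cramer's rule gives derivations $\delta_1,\dots,\delta_e$ in the variables $x$, with small coefficients, which kill the $P_i$ and are linearly independent where $J\neq0$. The \emph{test polynomials} of the system are the equations of $\EE$ and the coefficients of the vector fields $\delta_j-\sum_{i\leq n}\delta_j(x_i)\partial_i$, with denominators cleared. They are small, and they all vanish on $A$ if and only if $A$ is horizontal.

\begin{prop}\label{interp}
There is an adapted system for which $A$ is horizontal.
\end{prop}

\begin{proof}
Start from the empty system. We show that if $A$ is not horizontal, then one more polynomial can be added, at the cost of at most $m$ new parameters. The process then stops after at most $m-1$ steps. Note that $e\geq2$, since otherwise $A=K$.

It suffices to find a small polynomial $Q$ which, after substitution of the parameters, vanishes on $K$ but not on $A$. Indeed, the order of $Q|_A$ at a point of $A^\circ$ is at most $\deg Q\cdot\deg A$. So there is a shortest word in the $\delta_j$, of length between $1$ and $\poly(d)$, which takes $Q$ to a polynomial not vanishing identically on $K$. Omit the derivation applied last, and call the result $P_{c+1}$. It vanishes on $K$, and its differential along $A$ is nonzero at a general point of $K$.

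If a test polynomial vanishes on $K$ but not on $A$, take it for $Q$. Otherwise $A\subset\EE_{\tau^0}$, and there is a smooth point $\xi$ of $K$ in $A^\circ$ at which $T_\xi A$ is not contained in the span of the $\partial_i$. Add the coordinates of $\xi$ to the parameters. The leaf of the $\partial_i$ through $\xi$ is cut out near $\xi$ by the functions
$$x_j-\sum_{I\in\mathbb{N}^n}\frac{(\partial^Ix_j)(\xi)}{I!}\prod_{i\leq n}(x_i-\xi_i)^{I_i},\qquad j>n.$$
They vanish on the germ of $K$, and one of them, say $h$, has nonzero differential on $T_\xi A$. Put
$$N:=e!\,(2\deg K)^{e-1}+1,\qquad M:=N\deg K+1.$$
Let $h_M$ be the Taylor polynomial of $h$ of degree $M$. After clearing denominators it is small. The germ $A'$ of $A\cap\{h_M=0\}$ at $\xi$ is smooth of dimension $e-1$, and Cramer's rule gives $e-1$ derivations with small coefficients framing its tangent bundle.

Let $Q$ be an unknown polynomial of degree at most $N$ in the $e$ \'etale coordinates of $A^\circ$. We ask that $Q|_{A'}$ have order at least $M$ at $\xi$. Expressed through ordered monomials in the $e-1$ derivations, this is a system of at most $M^{e-1}$ linear equations whose coefficients are values of small polynomials at the parameters. There are at least $N^e/e!>M^{e-1}$ unknowns. Hence there is a nonzero solution whose entries are zero or, up to sign, minors of the system. The resulting $Q$ is small and is nonzero on $A$.

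In the analytic local ring of $A$ at $\xi$ we have $Q\in(h_M)+\mf{m}^M=(h)+\mf{m}^M$. So $Q|_K$ has order at least $M>N\deg K$ at $\xi$, and $Q$ vanishes on $K$ by B\'ezout's theorem.
\end{proof}

\begin{prop}\label{family}
Let $Z\subset X$ be irreducible, of positive dimension and of degree at most $d$, with $r=\rk\Lambda_Z\geq1$. There are a chart $\EE$ and a $\ol{\QQ}$-irreducible component $\mc{K}$ of the zero set of a family of small polynomials in variables $(\sigma,x)$, where $\sigma$ includes $\tau$, with the following properties.
\begin{enumerate}
\item The coordinates $(\tau,x)$ map $\mc{K}$ to $\EE$.
\item The closure $S_0$ of the projection of $\mc{K}$ to the $\sigma$-space has dimension $\dim\mc{K}-1$.
\item For some $\sigma_1\in S_0$ generic over $\ol{\QQ}$, the fiber $\mc{K}_{\sigma_1}$ has a component $K_1$ of degree $\poly(d)$ which lies over $t_0$ and satisfies $\Lambda(K_1)=\Lambda_Z$ up to $\Gamma$.
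\end{enumerate}
\end{prop}

\begin{proof}
Recall the Lefschetz theorem \cite[Part II, \S 5.1]{GM}: a general linear curve section of a smooth connected quasiprojective variety is connected, and its fundamental group surjects onto that of the variety. Take such a curve in $Z^{sm}$. Let $K$ be the closure, in a suitable chart, of the graph over this curve of a basis of $\Lambda_Z$. Then $K$ is horizontal, $\Lambda(K)=\Lambda_Z$, and $\deg K\ll d$ by Lemma \ref{graph}.

Let $A\supset K$ be given by Proposition \ref{interp}. The tautological sections are flat on $A^\circ$, and they are linearly independent because they are so along $K$. Thus $\Lambda(A^\circ)$ has rank at least $r$. It is a primitive sublattice of $\Lambda(K)$, so it equals $\Lambda_Z$. Add $\dim A-1$ general affine linear equations to the system, treating their coefficients as new parameters. By the Lefschetz theorem we obtain a horizontal curve $K_0$ with $\Lambda(K_0)=\Lambda_Z$, together with a system $P_1,\dots,P_{m-1}$ adapted to $K_0$. We write $a$, $J$ and $\delta$ for its parameter value, its minor and its single derivation.

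Let $S$ be the set of $\sigma=(\tau,s,\xi)$, with $\xi\in\Aff^m$, such that:
\begin{itemize}
\item $P_i(\sigma)=0$ for all $i$, and $(\delta^jG)(\sigma)=0$ for all test polynomials $G$ and all $0\leq j\leq\deg G\cdot\prod_i\deg P_i$;
\item $J(\sigma)\neq0$, and the $r$ tautological vectors at $\xi$ are linearly independent.
\end{itemize}
This is an open subset of the zero set of small polynomials. For $\sigma\in S$, let $K_\sigma$ be the component through $\xi$ of the zero set of the $P_i(\tau,s,\cdot)$. By B\'ezout's theorem the test polynomials vanish on $K_\sigma$, so it is a horizontal curve. For general $\xi_0\in K_0$, the point $\sigma_0=(\tau^0,a,\xi_0)$ lies in $S$.

Let $S_0$ be the closure of a component of $S$ through $\sigma_0$. The equations $P_i(\tau,s,x)=0$ define a subset of $S_0\times\Aff^m$ which is smooth of relative dimension one where $J\neq0$. Let $\mc{K}$ be its component containing the section $x=\xi$. Then (1) and (2) hold.

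Every component of the fiber of $S_0$ over $\tau^0$ has dimension at least $\dim S_0-k$. Since the coordinates of $\tau^0$ are algebraically independent, a proper $\ol{\QQ}$-subvariety of $S_0$ meets this fiber in smaller dimension. By Baire's theorem, the fiber contains generic points $\sigma_1$ of $S_0$ arbitrarily close to $\sigma_0$. For $\sigma_1$ close enough, $K_1:=K_{\sigma_1}$ lies over $t_0$. By the implicit function theorem, a finite set of loops generating $\pi_1(K_0\cap\{J\neq0\},\xi_0)$ deforms to loops in $K_1\cap\{J\neq0\}$. Hence $\Lambda(K_1)\subset\Lambda_Z$. The tautological sections give $\rk\Lambda(K_1)\geq r$, and (3) follows.
\end{proof}

\section{A curve away from the boundary}\label{sec:model}

Let $B\subset\CC$ be a finite set containing $0$, and let $z:\Sigma\to\CC\setminus B$ be a finite connected covering. We give $\Sigma$ the conformal metric $|dz|/\dist(z,B)$ and put
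$$\Sigma_L:=\{|z|\leq e^L,\ \dist(z,B)\geq e^{-L}\}\subset\Sigma.$$

\begin{thm}\label{model}
Let $Z$ be as in Proposition \ref{family}. There are a number $L_0=\poly(d)$ with $L_0\geq d$, a covering $\Sigma\to\CC\setminus B$ as above, and a smooth map $g:\Sigma\to X$ with the following properties.
\begin{enumerate}
\item The degree of the covering and the cardinality of $B$ are at most $L_0$. The points of $B$ have modulus at most $e^{L_0}/3$ and mutual distances at least $3e^{-L_0}$.
\item We have $\Lambda(\Sigma)=\Lambda_Z$ up to $\Gamma$.
\item For every $L\geq L_0$, we have on $\Sigma_L$
$$y\circ g\ll L^2,\qquad |dg|\ll L^2,\qquad|\ol{\partial}g|\ll e^{-d}L^2.$$
\end{enumerate}
\end{thm}

\begin{proof}
\emph{Step 1: identifying nearby fibers.} Fix a small closed ball $\mc{B}$ around $\tau^0$, and identify it with a neighborhood of $t_0$ in $T(\CC)$. By a partition of unity, lift the fields $\partial/\partial\tau_j$ to smooth sections of the logarithmic tangent bundle of the total space of $(\ol{X}_t)$. Flowing along the segment from $t$ to $t_0$ gives diffeomorphisms $\Psi_t:\ol{X}_t\to\ol{X}$. They preserve the boundary and depend smoothly on $t\in\mc{B}$.

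Cover the total space over $\mc{B}$ by finitely many compact sets, each contained in some $O_\nu$. The derivative of $f_{\nu i}$ along a lifted field is $f_{\nu i}$ times a smooth function. Hence, on these compact sets and for $t$ close to $t_0$,
\begin{equation}\label{flow}
f_{\nu i}\circ\Psi_t=f_{\nu i}\,e^{\psi_{\nu i}},\qquad\|\psi_{\nu i}\|_{C^1}\ll|t-t_0|.
\end{equation}

\emph{Step 2: a topologically trivial family.} Take $\mc{K}$, $S_0$, $\sigma_1$ and $K_1$ from Proposition \ref{family}. Choose a list $v$ of coordinates of $\sigma$, including $\tau$, which is a transcendence basis of $\ol{\QQ}(S_0)$. Choose a coordinate $z$ of $x$ such that $(v,z)$ is a transcendence basis of $\ol{\QQ}(\mc{K})$.

Consider the following finite list of nonzero rational functions on $\mc{K}$: the coordinates which do not vanish identically, and the $f_{\nu i}$ for which $O_\nu$ meets the image of $\mc{K}$. Each $f_{\nu i}$ is given on the intersection of $O_\nu$ with our chart by finitely many fixed quotients of polynomials. So Lemma \ref{elim} gives, for each $f$ in the list, a small irreducible relation $R_f(v,z,f)=0$.

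Let $b(v,z)$ be the squarefree part of the product of $z$ with the leading coefficients, the constant coefficients and the discriminants of all the $R_f$, taken with respect to the last variable. Let $b_0(v)$ be the product of the leading coefficient and the discriminant of $b$ with respect to $z$. Both polynomials are small and nonzero.

The normalization $\mc{K}'$ of $\{(v,z):b_0b\neq0\}$ in $\ol{\QQ}(\mc{K})$ is a finite \'etale cover, and all the functions in our list are units on it. In particular $\mc{K}'$ maps to $\EE$. The projection $\mc{K}'\to\{v:b_0(v)\neq0\}$ is a locally trivial fibration. Since $\sigma_1$ is generic, one connected component of the fiber over $v_1:=v(\sigma_1)$ is birational to $K_1$.

\emph{Step 3: a fiber of small height.} A nonzero polynomial does not vanish on a grid whose sides have more points than its degree. We can therefore choose a point $v_2$ such that
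$$b_0(v_2)\neq0,\qquad|\tau(v_2)-\tau^0|\leq e^{-d},$$
and such that the coordinates of $v_2$ are bounded elements of $\QQ(i)$ with common denominator at most $\exp(\poly(d))$. Join $v_1$ to $v_2$ by a path in the connected set $\{\tau\in\mc{B},\ b_0\neq0\}$, and carry the above component along it.

We arrive at a connected covering $\Sigma\to\CC\setminus B$ of degree at most $\deg K_1$, where $B$ is the set of roots of $b(v_2,\cdot)$. It comes with a holomorphic map $g_0:\Sigma\to X_t$, where $|t-t_0|\leq e^{-d}$. Put $g:=\Psi_t\circ g_0$. The path and the diffeomorphisms of Step 1 give a homotopy from $g$ to the original map into $X$, which proves (2).

After clearing denominators, $b(v_2,\cdot)$ is a separable polynomial over $\ZZ[i]$ of degree $\poly(d)$, with coefficients at most $\exp(\poly(d))$. Its leading coefficient and its discriminant have modulus at least $1$. This gives (1) for a suitable $L_0=\poly(d)$.

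The leading and the constant coefficient of $R_f(v_2,z,\cdot)$ are nonzero polynomials in $z$ over $\QQ(i)$, with denominators at most $\exp(\poly(d))$ and with all their roots in $B$. On $\Sigma_L$ they therefore have modulus at least $\exp(-L\poly(d))$, while all the coefficients have modulus at most $\exp(L\poly(d))$. Enlarging $L_0$, we get
$$\bigl|\log|f|\bigr|\leq L^2\quad\text{on }\Sigma_L,\qquad L\geq L_0.$$
Around a point of $\Sigma_L$, the lift of the disc of Euclidean radius $\dist(z,B)/2$ lies in $\Sigma_{L+1}$. Since $\log|f|$ is harmonic, the gradient estimate gives $|df/f|\ll L^2$ on $\Sigma_L$. Apply these two bounds to the $f_{\nu i}$. By \eqref{flow}, the form $g^*(df_{\nu i}/f_{\nu i})$ differs from the holomorphic form $g_0^*(df_{\nu i}/f_{\nu i})$ by $O(e^{-d}L^2)$ over the corresponding compact set. This proves (3).
\end{proof}

\begin{lemma}\label{geometry}
Let $L\geq L_0$.
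\begin{enumerate}
\item The set $\Sigma_L$ is a deformation retract of $\Sigma$. It is covered by $O(L^3)$ lifts of discs of Euclidean radius $\dist(z,B)/4$ centered at points of $\Sigma_L$. In particular it has area $O(L^3)$.
\item If $L_1\geq2L+2$, there is a Lipschitz function $\chi:\Sigma\to[0,1]$, equal to $1$ on $\Sigma_{L+1}$ and supported in $\Sigma_{L_1}$, with $\int|d\chi|^2\ll L^2/L_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The complement of $z(\Sigma_L)$ in $\CC\setminus B$ is a disjoint union of punctured discs around $\infty$ and the points of $B$. This gives the retraction. To cover $z(\Sigma_L)$, one needs $O(1)$ discs for each nearest point of $B$ and each of the $O(L)$ dyadic ranges of $\dist(z,B)$. Each disc has at most $L$ lifts. For (2), take $\chi$ affine in the logarithm of the radius on each of the $\#B+1$ annuli making up $z(\Sigma_{L_1}\setminus\Sigma_{L+1})$.
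\end{proof}

\section{The discriminant of the fixed part}\label{sec:fixed}

\subsection{A differential inequality}
Choose a smooth splitting of the weight filtration of $\ol{E}$ over $\ol{X}$, and use it to identify $E$ with $\Gr E$. Then
$$\nabla=\nabla^h+\theta+\theta^*+\beta.$$
Here $\nabla^h$ is the unitary Hodge connection of $\Gr\mc{H}$, the Higgs field $\theta$ satisfies $\nabla^h\theta=0$ as a $2$-form, and $\beta$ lowers the weight. Since $\nabla$ has logarithmic poles, $\beta$ is bounded in the metric of $\ol{E}$.

Let $0<\varepsilon\leq1$. Number the nonzero graded pieces $1,2,\dots$ by increasing weight, and multiply the Hodge norm of the $j$-th one by $\varepsilon^{-j}$. Write $\|\cdot\|$ for the orthogonal sum of these norms. By (H1), the operator norms for $\|\cdot\|$ satisfy
\begin{equation}\label{beta}
|\theta|\ll1,\qquad|\beta|\ll\varepsilon\,y^{O_*(1)},
\end{equation}
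and $\|\cdot\|$ differs from the norm of $\ol{E}$ by a factor $\ll(y/\varepsilon)^{O_*(1)}$. Implied constants do not depend on $\varepsilon$. We use the same notation for $E^{\oplus j}$, where $j\leq\ell$.

For a nonzero local flat section $w$ of $E^{\oplus j}$, put
$$u:=\log\|w\|^2,\qquad a:=\frac{\langle\theta w,w\rangle}{\|w\|^2},\qquad\alpha:=-4\operatorname{Im}a.$$

\begin{lemma}\label{curv}
Put $c:=1/(8\ell^2)$. At a point where $|\beta|\leq1$, we have $|du|,|\alpha|,|d\alpha|\ll1$, and every real tangent vector $v$ satisfies
\begin{align*}
du(v)&=\alpha(iv)+O(|\beta||v|),\\
d\alpha(v,iv)&\geq2c\,\bigl(\alpha(v)^2+\alpha(iv)^2\bigr)-O(|\beta||v|^2).
\end{align*}
\end{lemma}

\begin{proof}
We may assume that $\|w\|=1$ at the point. Flatness gives $\nabla^hw=-(\theta+\theta^*+\beta)w$. Hence $du=-4\operatorname{Re}a+O(|\beta|)$, which is the first formula. Since $\nabla^h\theta=0$,
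\begin{align*}
da(v,v')={}&\langle\theta(v')\nabla^h_vw,w\rangle+\langle\theta(v')w,\nabla^h_vw\rangle\\
&-\langle\theta(v)\nabla^h_{v'}w,w\rangle-\langle\theta(v)w,\nabla^h_{v'}w\rangle-(du\wedge a)(v,v').
\end{align*}
The three bounds follow from these formulas and \eqref{beta}.

Put $\Theta:=\theta(v)$ and $\lambda:=a(v)$. Up to $O(|\beta||v|)$ we have $\nabla^h_vw=-(\Theta+\Theta^*)w$ and $\nabla^h_{iv}w=-i(\Theta-\Theta^*)w$. Substituting gives $da(v,iv)=-2iq+O(|\beta||v|^2)$, where
$$q:=\|\Theta w\|^2+\|\Theta^*w\|^2-2|\lambda|^2=\|(\Theta-\lambda)w\|^2+\|(\Theta-\lambda)^*w\|^2.$$
Thus $d\alpha(v,iv)=8q+O(|\beta||v|^2)$.

In each graded piece of $\mc{H}$, number the nonzero Hodge summands $1,2,\dots$ by increasing Hodge degree. Let $\Xi$ act on each summand by its number. Then $\Xi$ is self-adjoint of norm at most $\ell$, and $[\Theta,\Xi]=\Theta$. Therefore
$$\lambda=\langle[\Theta-\lambda,\Xi]w,w\rangle=\langle\Xi w,(\Theta-\lambda)^*w\rangle-\langle(\Theta-\lambda)w,\Xi w\rangle,$$
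so $|\lambda|^2\leq2\ell^2q$. Since $\alpha(v)^2+\alpha(iv)^2=16|\lambda|^2$, the lemma follows.
\end{proof}

\subsection{Two short branches}
Let $g:\Sigma\to X$ be as in Theorem \ref{model}. Write $|\cdot|$ for the norm of $\ol{E}$.

\begin{prop}\label{branches}
Let $L=\poly(d)$ with $L\geq L_0$, and let $d$ be large. Let $w$ be a germ at $x_0\in\Sigma_L$ of a flat section of $g^*E^{\oplus j}$ which is not invariant under $\pi_1(\Sigma)$. Then there are $L'=\poly(d)$, a point $x\in\Sigma_{L'}$, and two distinct branches $w',w''$ of $w$ at $x$, such that
$$|w'(x)|,\ |w''(x)|\leq L'\,|w(x_0)|.$$
\end{prop}

\begin{proof}
Put $L_1:=L^{20}$. By \eqref{beta} and Theorem \ref{model}(3), we can choose $\varepsilon$ with $1/\varepsilon=\poly(d)$ such that $|\beta|\leq L_1^{-8}$ on $g(\Sigma_{L_1})$. As $d$ is large, we also have $e^{-d}\leq L_1^{-8}$.

For any branch of $w$, pull $u$ and $\alpha$ back to $\Sigma$. On $\Sigma_{L_1}$ we have $|dg|\ll L_1^2$ and $|\ol{\partial}g|\ll L_1^{-6}$. We identify $2$-forms with functions by means of the area form. Lemma \ref{curv} then gives, on $\Sigma_{L_1}$,
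\begin{equation}\label{pull}
|\alpha|\ll L_1^2,\qquad\alpha=*du+O(L_1^{-6}),\qquad d\alpha\geq2c|\alpha|^2-O(L_1^{-4}).
\end{equation}
In particular $du\wedge\alpha=|\alpha|^2+O(L_1^{-4})$.

Scale $w$ so that $u(x_0)=0$, and define $u_0>1$ by $e^{-cu_0}=L_1^{-8}$. Since $e^{u_0}=\poly(d)$, it suffices to find a point of $\Sigma_{L_1}$ at which two distinct branches satisfy $u<u_0+1$. Suppose that there is none.

Let $\Omega\subset\Sigma_{L_1}$ be the relatively open set where some branch satisfies $u<u_0+1$. This branch is unique, so it is a single valued flat section over $\Omega$. From now on $u$ and $\alpha$ refer to it. All branches satisfy a common bound on $|du|$, so $\{x\in\Omega:u(x)\leq u_0\}$ is closed in $\Sigma_{L_1}$. Put
$$\phi(t):=\max\bigl\{\min\{1,e^{-ct}\}-e^{-cu_0},\,0\bigr\}.$$
Then $0\leq\phi\leq1$, and $0\geq\phi'\geq-c\phi-cL_1^{-8}$ almost everywhere.

Take $\chi$ from Lemma \ref{geometry}(2). The form $\chi^2\phi(u)\alpha$, extended by zero, is Lipschitz and compactly supported on $\Sigma$. Apply Stokes' theorem and \eqref{pull}, and recall that $\Sigma_{L_1}$ has area $O(L_1^3)$:
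\begin{align*}
0&=\int\chi^2\phi(u)\,d\alpha+\chi^2\phi'(u)\,du\wedge\alpha+2\chi\phi(u)\,d\chi\wedge\alpha\\
&\geq c\int\chi^2\phi(u)|\alpha|^2-2\int\chi\phi(u)|d\chi||\alpha|-O(L_1^{-1}).
\end{align*}
By the Cauchy-Schwarz inequality,
$$\int\chi^2\phi(u)|\alpha|^2\ll\int|d\chi|^2+L_1^{-1}\ll L^{-18}.$$

Let $\psi:=\min\{\max\{u,0\},1\}$ on $\Omega$, and let $\psi:=1$ on the rest of $\Sigma_{L_1}$. This is a Lipschitz function with $\psi(x_0)=0$. We have $\phi(u)\gg1$ where $u\leq1$, and $|dg|\ll L^2$ on $\Sigma_{L+1}$. Hence
$$\int_{\Sigma_{L+1}}|d\psi|^2\ll L^{-18},\qquad\sup_{\Sigma_{L+1}}|d\psi|\ll L^2.$$

Consider one of the discs of Lemma \ref{geometry}(1). Its double lies in $\Sigma_{L+1}$. The value of $\psi$ at a point of the disc differs by $O(L^2\rho)$ from the mean of $\psi$ over a disc of small radius $\rho$ around that point. By the Poincar\'e inequality, this mean differs by $O(L^{-9}/\rho)$ from the mean over the doubled disc. Taking $\rho=L^{-11/2}$, we see that the oscillation of $\psi$ on the disc is $O(L^{-7/2})$.

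The connected set $\Sigma_L$ is covered by $O(L^3)$ such discs, so $\psi\ll L^{-1/2}$ on $\Sigma_L$. As $L\geq d$ is large, it follows that $\Sigma_L\subset\Omega$. Then $w$ is single valued on $\Sigma_L$, and hence on $\Sigma$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{fixed}]
We may assume that $\dim Z>0$ and $\Lambda_Z\neq0$. Let $\deg Z\leq d$, take $g:\Sigma\to X$ from Theorem \ref{model}, and let $\Lambda$ be the lattice of global sections of $g^*\mc{H}_{\ZZ}$.

Call a primitive sublattice $M$ of a fiber of $g^*\mc{H}_{\ZZ}$ \emph{good} if it contains $\Lambda$, lies over a point of $\Sigma_L$ with $L=\poly(d)$, and has a basis of norm $\poly(d)$. By (H1) and Theorem \ref{model}(3), the last condition means that this basis has integer coordinates of absolute value $\poly(d)$ in the trivialization over some $\Phi_i$. The whole fiber at a point of $\Sigma_{L_0}$ is good.

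Suppose that $M\neq\Lambda$ is good, with such a basis $w=(w_1,\dots,w_j)$. Then $w$ is not invariant. Let $w',w''$ be the branches given by Proposition \ref{branches}, and put
$$M':=\Bigl\{\sum_ia_iw_i'\ :\ a\in\ZZ^j,\ \sum_ia_i(w_i'-w_i'')=0\Bigr\}.$$
This lattice is primitive, contains $\Lambda$, and has smaller rank than $M$. The defining equations have integer coefficients of absolute value $\poly(d)$, so $M'$ is good.

After at most $\ell$ steps we find that $\Lambda$ is good. This is the first assertion. It follows that each lattice $\Lambda\cap\mc{W}_j$, and hence each $\Gr_j\Lambda\subset\Gr_jH_{\ZZ}$, is generated by vectors with coordinates $\poly(d)$. Therefore $\Delta(\Lambda_Z)=\poly(d)$.
\end{proof}

\section{Degrees of Hodge loci}\label{sec:locus}

The following lemma is a variant, for isometric embeddings, of the main result of \cite{Orr}.

\begin{lemma}\label{reduction}
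Let $M:E_1\to E_2$ be an isometric embedding of Euclidean spaces of dimension at most $\ell$, with $c$-reduced bases $(f_j)$ and $(e_i)$. Suppose that the matrices of $M$ and of its adjoint $M^*$ have entries in $q^{-1}\ZZ$, where $q\geq1$ is an integer. Then the entries of $M$ are $\ll_{c,\ell}q^{2\ell}$.
\end{lemma}

\begin{proof}
For a reduced basis, $|\sum a_ie_i|$ is comparable to $\max_i|a_i||e_i|$, and $|e_i|\ll|e_j|$ for $i<j$. Since $M$ and $M^*$ have norm at most $1$,
$$|M_{ij}|\ll|f_j|/|e_i|,\qquad|M^*_{ji}|\ll|e_i|/|f_j|.$$
List the lengths of all the $e_i$ and $f_j$ in increasing order. Cut the list wherever the ratio of two consecutive terms exceeds $C_1q$, for a large constant $C_1=C_1(c,\ell)$. The vectors below a given cut form initial segments of the two bases, and span subspaces $E_1'$ and $E_2'$.

An entry of modulus less than $1/q$ is zero, so $ME_1'\subset E_2'$ and $M^*E_2'\subset E_1'$. The second inclusion says that $M$ maps $E_1'^{\perp}$ into $E_2'^{\perp}$. Thus $M$ respects the filtrations defined by the cuts, and also their orthogonal splittings $\sigma_1$ and $\sigma_2$. That is,
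$$M=\sigma_2\circ\operatorname{gr}M\circ\sigma_1^{-1}.$$
The matrices of $\sigma_1^{\pm1}$ and $\sigma_2$ are bounded because the Gram-Schmidt coefficients are bounded. The entries of $\operatorname{gr}M$ are those $M_{ij}$ for which no cut separates $|e_i|$ from $|f_j|$, and these are $\ll(C_1q)^{2\ell}$.
\end{proof}

\begin{lemma}\label{count}
Let $I_i$ be the set of homomorphisms $\iota:\Lambda\to H_{\ZZ}$ which are embeddings at some point of $\Phi_i$. Then $\#I_i\ll\Delta(\Lambda)^{O_*(1)}$.
\end{lemma}

\begin{proof}
Embeddings are injective, so we may assume that $\rk\Lambda\leq\ell$. Choose for each $\Gr_j\Lambda$ a $\ZZ$-basis which is $2$-reduced for the Hodge metric. Lift these bases to a basis of $\Lambda$. Adjusting the lifts by integer vectors of lower weight, we may assume that the $\mf{sl}_2$-splitting $s_\Lambda$ is a unitriangular matrix with entries in $[-1,1]$.

Let $\iota$ be an embedding at $x\in\Phi_i$. The map $\Gr_j\iota$ preserves the polarizations and commutes with the Weil operators. It is therefore an isometric embedding for the Hodge metrics, and its adjoint for these metrics equals its adjoint for the polarizations. Use on $\Gr_jH_{\QQ}$ a basis from (H3) which is reduced at $x$. Then the matrices of $\Gr_j\iota$ and of its adjoint have a common denominator $q\ll\Delta(\Lambda)$. By Lemma \ref{reduction}, the entries of $\Gr\iota$ are $\ll\Delta(\Lambda)^{2\ell}$.

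By (H4) we have $\iota=s_x\circ\Gr\iota\circ s_\Lambda^{-1}$ with $s_x$ bounded. So the entries of the integer matrix $\iota$ are $\ll\Delta(\Lambda)^{2\ell}$ as well.
\end{proof}

\begin{proof}[Proof of Theorem \ref{locus}]
We have
$$X(\Lambda)\cap\Phi_i=\bigcup_{\iota\in I_i}X_{i,\iota},\qquad X_{i,\iota}:=\{x\in\Phi_i:\iota(F^p\Lambda_{\CC})\subset\mc{F}^p_x\text{ for all }p\}.$$
The sets $X_{i,\iota}$ are closed analytic in $\Phi_i$. By (H2) they belong to a definable family independent of $\Lambda$, parametrized by the filtered subspaces of $H_{\CC}$. As the $I_i$ are finite, $X(\Lambda)$ is closed analytic and definable. It is algebraic by the definable Chow theorem \cite{PS}.

Let $d_j$ be the total degree of the $j$-dimensional components of $X(\Lambda)$. The intersection of $X(\Lambda)$ with a general linear space $\Pi$ of codimension $j$ has at least $d_j$ isolated points. Each of them is isolated in some $X_{i,\iota}\cap\Pi$. By o-minimality, the number of isolated points of $X_{i,\iota}\cap\Pi$ is bounded independently of $\Lambda$, $\iota$ and $\Pi$. Hence $d_j\ll\sum_i\#I_i$, and Lemma \ref{count} completes the proof.
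\end{proof}

\begin{lemma}\label{rank}
Every irreducible component $Y$ of $X(\Lambda)$ satisfies $\rk\Lambda_Y\geq\rk\Lambda$.
\end{lemma}

\begin{proof}
Some $X_{i,\iota}$ contains a nonempty open subset of $Y^{sm}$. By analytic continuation, all the translates of $\iota$ under the monodromy of $Y^{sm}$ are embeddings on this subset. They lie in the finite set $I_i$, so the image of $\iota$ is fixed by $\bP_Y$.
\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

Let $\mc{T}$ be the variation of Lemma \ref{tensors}. It has rank $O_*(1)$, and the lattice $\Lambda_Z(\mc{T})$ determines $\bP_Z$.

\begin{proof}[Proof of Theorem \ref{closure}]
We apply Theorems \ref{fixed} and \ref{locus} to $\mc{T}$. Let $Y$ be a weakly special closure of $Z$. By Lemma \ref{inclusion} we have $\bP_Y=\bP_Z$, so $\Lambda:=\Lambda_Y(\mc{T})$ equals $\Lambda_Z(\mc{T})$. By Theorem \ref{fixed}, $\Delta(\Lambda)=\poly(d)$.

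Since $X(\Lambda)$ is closed, $Y$ lies in one of its components $Y'$. By Lemma \ref{inclusion}, $\Lambda_{Y'}(\mc{T})\subset\Lambda$, and by Lemma \ref{rank} equality holds. Hence $\bP_{Y'}=\bP_Y$, and $Y'=Y$ because $Y$ is weakly special. Theorem \ref{locus} now gives $\deg Y\leq\deg X(\Lambda)=\poly(d)$.

By Theorem \ref{fixed} there are only $\poly(d)$ possibilities for $\Lambda_Z(\mc{T})$ up to $\Gamma$. This proves the second assertion.
\end{proof}

The next proposition follows the proof of \cite[Theorem A]{BCFN}, with the Zariski closure of $U$ replaced by a variety of controlled degree.

\begin{prop}\label{shrink}
Let $U\subset V$ be as in Theorem \ref{main}. There is an irreducible subvariety $V_1$ with $U\subset V_1\subset V$ such that the Zariski closure $Z$ of $p_X(V_1)$ satisfies
$$\deg Z=\poly(\deg V),\qquad\dim\cD_Z\leq\dim V_1-\dim U.$$
\end{prop}

\begin{proof}
Let $\FF\to X$ be the bundle of isomorphisms $p:E_x\to H_{\CC}$. Composing $p$ with a local flat frame $H_{\CC}\to E_x$ gives a locally defined map $f:\FF\to\GL(H_{\CC})$, whose fibers are the leaves of the connection. The form $\omega:=df\cdot f^{-1}$ does not depend on the flat frame, and it is algebraic. The map $\pi(x,p):=(x,p(\mc{F}_x^\bullet))$, from $\FF$ to the product of $X$ with a flag variety, is also algebraic.

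Let $Z\subset X$ be irreducible and let $p\in\FF$ lie above $Z^{sm}$. Denote by $\FF_{Z,p}$ the set of frames over $Z^{sm}$ which take the same values as $p$ on all the global flat sections of $\mc{T}|_{Z^{sm}}$. This set is stable under parallel transport. By Lemma \ref{tensors} it is a torsor over $Z^{sm}$ under the group $\bG$ obtained by writing $\bP_{Z,\CC}$ in the frame $p$. By Lemma \ref{graph} and B\'ezout's inequality, it is algebraic of degree $\ll\deg Z$. The fibers of $\pi$ on $\FF_{Z,p}$ have dimension $\dim\bG-\dim\cD_Z$.

We may replace $U$ by a small connected open subset of its smooth locus, and we do so whenever convenient. Then $U$ lifts under $\pi$ to a submanifold $\widetilde{U}$ of a leaf. Let $N$ be an irreducible component, containing $\widetilde{U}$, of the preimage under $\pi$ of the closure of $V$. We have $\deg N\ll\deg V$.

Write $Z$ for the closure of the image of $N$ in $X$. We repeatedly intersect $N$ with an algebraic set containing $\widetilde{U}$, and keep a component containing $\widetilde{U}$, as long as one of the following cases occurs.

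(a) \emph{The image of $\widetilde{U}$ lies in the singular locus of $Z$.} Intersect with the preimage of a hypersurface of degree $\ll\deg Z$ which contains this locus but not $Z$.

(b) \emph{The set $\widetilde{U}$ lies above $Z^{sm}$, but $N$ is not contained in the closure of $\FF_{Z,p}$, where $p\in\widetilde{U}$.} Intersect with this closure. It contains $\widetilde{U}$ because $\widetilde{U}$ is connected and lies in a leaf.

For the remaining cases, work in an affine chart meeting $\widetilde{U}$. At its general point, $N$ is cut out transversally by polynomials of degree at most $\deg N$. By Cramer's rule there are polynomials $R,R_0,\dots,R_s$ of degree $\ll\deg N$ with the following properties. The set $N^\circ:=N\cap\{R\neq0\}$ is nonempty and smooth, the form $\omega$ has constant rank on it, and the $R_i(p)$ are Pl\"ucker coordinates of $\mf{h}_p:=\omega(T_pN)$ for $p\in N^\circ$.

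(c) \emph{The polynomial $R$ vanishes on $\widetilde{U}$.} Intersect with $\{R=0\}$.

(d) \emph{We have $\widetilde{U}\subset N^\circ$, but $\mf{h}_p$ is not constant on $N^\circ$.} Locally, $f|_{N^\circ}$ is a submersion onto a submanifold $M$ of $\GL(H_{\CC})$. So $\mf{h}_p=T_{f(p)}M\cdot f(p)^{-1}$ depends only on $f(p)$, and it is constant along $\widetilde{U}$. Hence some linear combination of the $R_i$ vanishes on $\widetilde{U}$ but not on $N$. Intersect with its zero set.

Each step lowers $\dim N$ and replaces $\deg N$ by $O((\deg N)^2)$. After at most $n+\ell^2$ steps, none of the cases occurs and $\deg N=\poly(\deg V)$. Remove from $N^\circ$ the points above the singular locus of $Z$. Then $\widetilde{U}\subset N^\circ\subset\FF_{Z,p}$, and $\mf{h}_p$ is a constant subspace $\mf{h}$ of $\mf{g}:=\operatorname{Lie}\bG$.

We claim that $\mf{h}=\mf{g}$. The right invariant distribution defined by $\mf{h}$ has the integral manifold $M$, so $\mf{h}$ is a Lie subalgebra. Normalize the flat frame so that $f(p)=1$ at a point $p\in N^\circ$. Since $df\cdot f^{-1}$ takes values in $\mf{h}$, all continuations of $f$ along $N^\circ$ lie in the connected Lie subgroup with Lie algebra $\mf{h}$. This subgroup therefore contains the monodromy group of $N^\circ$. As $N^\circ\to Z$ is dominant, that monodromy group has finite index in the monodromy group of $Z^{sm}$, and it is Zariski dense in $\bG$. By Chevalley's theorem \cite[Cor.~7.9]{Bor}, $\mf{h}\supset[\mf{g},\mf{g}]$. By Lemma \ref{tensors}, $\bG/[\bG,\bG]$ is a vector group, so each of its linear subspaces is algebraic. Zariski density now gives $\mf{h}=\mf{g}$.

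Since $\omega$ vanishes on $\widetilde{U}$, we obtain $\dim N-\dim U\geq\dim\bG$. Let $V_1$ be the intersection of $V$ with the closure of $\pi(N)$. Then
$$\dim V_1\geq\dim N-(\dim\bG-\dim\cD_Z)\geq\dim U+\dim\cD_Z,$$
and $\deg Z\ll\deg N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Take $Z$ from Proposition \ref{shrink}, and let $Y$ be a weakly special closure of $Z$. By Lemma \ref{inclusion}, $\dim\cD_Y=\dim\cD_Z\leq\dim V-\dim U$. By Theorem \ref{closure}, $\deg Y=\poly(\deg V)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{optimal}]
Let $V$ be the closure of $Z\times\cD_A$ in $X\times\cD$. By Lemma \ref{tensors} the orbits $\cD_A$ have bounded degree, so $\deg V\ll d$. Let $U\subset V$ be the graph of a branch of the period mapping over a small open subset of $A^{sm}$. Proposition \ref{shrink} gives $V_1\subset V$ and an irreducible $A'$ of degree $\poly(d)$, with $A\subset A'\subset Z$ and
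$$\dim\cD_{A'}\leq\dim V_1-\dim A\leq\dim A'+\dim\cD_A-\dim A.$$
Weak optimality forces $A'=A$. Now apply Theorem \ref{closure} to $A$.
\end{proof}

\section{Lower bounds for the exponent}\label{lower}

Consider the Kummer variation attached to a morphism $h:X\to\mathbb{G}_m^j$. For this variation, $\dim\bP_Z=\dim\cD_Z$ is the dimension of the smallest coset of a subtorus containing $h(Z)$. A weakly special closure of $Z$ is a component of the preimage of this coset.

First let $X=\mathbb{G}_m^n$ with $n\geq2$, and let $h$ be the identity. Put $u_i:=t-i$, and let $Z_N$ be the curve
$$(x_1,\dots,x_n)=(u_1^N,\ u_2^N/u_1,\ \dots,\ u_{n-1}^N/u_{n-2},\ 1/u_{n-1}).$$
It has degree $\ll N$. Its weakly special closure is the subtorus $x_1x_2^N\cdots x_n^{N^{n-1}}=1$, of degree at least $N^{n-1}$. So $\kappa\geq n-1$ in Theorem \ref{closure}. Taking $V=Z_N\times\cD_{Z_N}$ gives the same bound in Theorem \ref{main}.

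In a torus, a two-dimensional coset generated by a curve $Z$ is a translate of the closure of $Z\cdot Z$, so its degree is $\ll(\deg Z)^2$. No such bound holds for general $X$. Let $j\geq1$, and let $X\subset\Aff^{j+2}$, with coordinates $(s,t,y_1,\dots,y_j)$, be the open set where the functions $y_i$ and $x_i:=t-i+sy_i$ are nonzero. Let $h$ be given by these $2j$ functions. For $N\geq2$, the curve
$$Z_N:=\{s=0,\ y_i=(t-i)^N\text{ for all }i\}$$
has degree at most $N$. The smallest coset containing its image is $\{y_i=x_i^N\text{ for all }i\}$. The preimage of this coset is described by the equations
$$x_i-sx_i^N+i=t,\qquad i=1,\dots,j,$$
and it is \'etale over the $(s,t)$-plane along $Z_N$. For general $s$, the $j$ polynomials on the left have pairwise disjoint sets of finite critical values, so their fiber product over the $t$-line is irreducible. Hence the weakly special closure of $Z_N$ is a surface of degree at least $N^j$.

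We do not know whether the exponent in Theorems \ref{main} and \ref{closure} can be taken to depend on $n$ alone.

\appendix
\section{Monodromy groups and invariant tensors}\label{app}

We keep the conventions of Section \ref{sec:conv}.

\begin{lemma}\label{inclusion}
Let $Z\subset Y$ be irreducible subvarieties of $X$. For compatible choices of paths, $\bP_Z\subset\bP_Y$. If these groups are equal, then $\cD_Z=\cD_Y$.
\end{lemma}

\begin{proof}
Let $Y'\to Y$ be a projective resolution which is an isomorphism over $Y^{sm}$. The map $\pi_1(Y^{sm})\to\pi_1(Y')$ is surjective, so $Y'$ has connected algebraic monodromy group $\bP_Y$, and all its periods lie in $\cD_Y$. Some irreducible $Z'\subset Y'$ dominates $Z$. A dominant morphism of smooth connected varieties has image of finite index on fundamental groups. Hence $\bP_Z=\bP_{Z'}\subset\bP_Y$, and $\cD_Z$ is the $\bP_Z(\CC)$-orbit of a point of $\cD_Y$.
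\end{proof}

\begin{lemma}\label{tensors}
The groups $\bP_{Z,\CC}$ are generated by unipotent one-parameter subgroups, and have degree $O_*(1)$ in $\operatorname{End}(H_{\CC})$. There is an admissible graded-polarized integral variation $\mc{T}$ of rank $O_*(1)$, obtained from $\mc{H}$ by tensor operations, such that each $\bP_Z$ is the pointwise stabilizer in $\GL(H)$ of its invariants in the fiber of $\mc{T}$.
\end{lemma}

\begin{proof}
By Andr\'e \cite[Cor.~2]{A}, the radical of $\bG:=\bP_{Z,\CC}$ is unipotent, which gives the first assertion. It follows that $\bG$ is the closure of a product of at most $\ell^2$ unipotent one-parameter subgroups. Each of these is parametrized by polynomials of degree less than $\ell$. So $\bG$ is a closed subvariety of $\operatorname{SL}(H_{\CC})\subset\operatorname{End}(H_{\CC})$ of degree at most some $b=b(\ell)$, and it is the zero set of polynomials of degree at most $b$.

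Let $R$ be the space of all polynomials of degree at most $b$ on $\operatorname{End}(H)$, on which $\GL(H)$ acts by left translation. Then $\bG$ is the stabilizer of the subspace of $R_{\CC}$ vanishing on $\bG$, and hence of a line in the exterior algebra $\bigwedge R_{\CC}$. It fixes this line pointwise because it has no nontrivial characters. Take for $\mc{T}$ the variation corresponding to $\bigwedge R$.
\end{proof}

\begin{lemma}\label{graph}
Let $Z\subset X$ be irreducible, and let $w$ be a flat section of $E^{\oplus r}$ over $Z^{sm}$, where $r\leq\ell$. The graph of $w$ in the total space of $E^{\oplus r}$ is algebraic, of degree $\ll\deg Z$. The same statement holds for the variation $\mc{T}$.
\end{lemma}

\begin{proof}
Let $Z'\to\ol{X}$ be a resolution of the closure of $Z$ on which the preimage of $\partial X$ is a normal crossing divisor. Since the residues are nilpotent, the pullback of $\ol{E}$ to $Z'$ is again a canonical extension. So $w$ extends to a holomorphic, and hence algebraic, section on $Z'$.

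The section $(w,1)$ defines a morphism from $Z'$ to the bundle of lines in $\ol{E}^{\oplus r}\oplus\mc{O}$, under which $\mc{O}(1)$ pulls back to the trivial bundle. Fix an ample line bundle $\mc{L}$ on $\ol{X}$ such that $\mc{O}(1)\otimes\mc{L}$ is very ample. For this polarization the graph has degree $\deg_{\mc{L}}\ol{Z}\ll\deg Z$.
\end{proof}

\end{document}
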